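\documentclass[11pt, oneside, reqno]{amsart}
\usepackage{geometry, amssymb, amsthm, enumerate, hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Definition}{Definition}

\title[Analytic waves on Schwarzschild--AdS]{Nonlinear stability for analytic waves on Schwarzschild--anti-de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study semilinear Klein--Gordon equations outside a Schwarzschild--anti-de Sitter black hole, with Dirichlet conditions at infinity. Because of stable trapping, linear waves of finite regularity decay only logarithmically, and the fate of small nonlinear waves has been the subject of opposing conjectures. We prove stability in an analytic class. For almost every Klein--Gordon mass above the conformal value, small solutions which are analytic in the angles, and in a sufficiently wide strip of complex time, exist globally, remain small and decay like an inverse power of time. The nonlinearity may be any polynomial vanishing to second order, and no symmetry is assumed. This confirms, for such fields, the stability predicted by Dias, Horowitz, Marolf and Santos.
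\end{abstract}
\maketitle

\section{Introduction}

Consider the semilinear Klein--Gordon equation
\begin{equation}\label{kg}
\Box_g\psi-\mu\psi=\sum_{p=2}^{p_0}a_p\psi^p
\end{equation}
outside a Schwarzschild--anti-de Sitter black hole of mass $M>0$:
\[
g=-f\,dt^2+f^{-1}dr^2+r^2g_{S^2},\qquad f=1+r^2-\frac{2M}{r}.
\]
The $a_p$ are arbitrary complex constants. We take $\mu=\nu^2-\frac94$ with $\nu>\frac12$, which means that $\mu$ exceeds the conformal value $-2$, and impose Dirichlet conditions at infinity. We ask whether small solutions stay small and eventually fall into the black hole.

Introduce $x=\int_r^\infty f^{-1}dr\in(0,\infty)$ and the advanced time $v=t-x$. Infinity is at $x=0$, and the future horizon is reached as $x\to\infty$ with $v$ fixed. For $u=r\psi$, equation \eqref{kg} becomes the case $F=0$ of
\begin{equation}\label{eq}
2\p_v\p_xu-\p_x^2u-w\Delta_{S^2}u+V_0u=Q(u)+F,
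\end{equation}
where
\[
w=\frac f{r^2},\qquad V_0=zf+\frac{2Mw}{r},\qquad z=\nu^2-\frac14>0,\qquad Q(u)=-w\sum_pa_pr^{3-p}u^p.
\]
The function $w$ increases from $w(0)=1$ to a non-degenerate maximum $w_*$ at the photon sphere $x=x_*$, and then decreases to zero. Waves of large angular momentum $\ell$ can therefore be confined between infinity and the photon sphere.

\subsection{Solutions of finite regularity}
Holzegel--Smulevici \cite{HS1,HS2} showed that linear waves of finite regularity decay logarithmically, and in general no faster. Correspondingly, there are quasinormal modes whose lifetime is exponential in $\ell$ \cite{Gannot}. Graf--Holzegel \cite{GH} obtained the same sharp decay for linearised gravity. This rate is far too slow for the usual nonlinear arguments. Although the black hole is stable within spherical symmetry \cite{HS3}, it was conjectured in \cite{HS1} to be unstable in general. Numerical evidence for instability is given in \cite{FR}, and Kehle--Moschidis \cite{KM} have recently proved weakly turbulent growth of Sobolev norms for a nonlinear scalar model.

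On the other hand, Dias--Horowitz--Marolf--Santos \cite{DHMS} argued that the long-lived modes are not resonant enough to sustain a cascade, and predicted nonlinear stability. Crump--Santos \cite{CS} found numerically that analytic perturbations of the five dimensional black hole decay like a power of time, and predicted an exponent proportional to the radius of analyticity.

We know of no previous theorem on the side of stability without symmetry. For subcritical real equations the energy gives global existence, but no rate of decay. The nonlinear decay rates of Joly--Laurent \cite{JL} for damped waves with trapping require the linear decay to be sufficiently fast. For a discussion of the general problem of nonlinear waves with stable trapping, see \cite{BCPS}.

\subsection{Analytic solutions}
Let $H$ be the energy space on the ingoing light cones $\{v=\textrm{const.}\}$, defined in \S\ref{spaces}, and let $\Pi_\ell$ project onto spherical harmonics of degree $\ell$. We measure angular analyticity in the space $\cH_\rho$ with norm
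\[
\|u\|_\rho=\sum_{\ell\geq0}e^{\rho\ell}(1+\ell)^2\|\Pi_\ell u\|_H .
\]
This norm controls $\sup|\psi|$, up to and including the horizon. We measure analyticity in time on the rectangles
\[
\cD(T,\sigma)=\{v\in\mathbb C:\ 0<\Re v<T,\ |\Im v|<\sigma\}.
\]

\begin{Theorem}\label{main}
Fix $M>0$. For almost every $\mu>-2$ there exist $\sigma_0,c>0$ with the following property. Given $a_2,\dots,a_{p_0}$, $\sigma\geq\sigma_0$ and $\rho,\eta>0$, there is $\epsilon>0$ such that every holomorphic solution $u:\cD(1,\sigma)\to\cH_\rho$ of \eqref{eq} with $F=0$ and $\sup\|u\|_\rho\leq\epsilon$ extends to a holomorphic solution $u:\cD(\infty,\sigma-1)\to\cH_{\rho/2}$. It satisfies
\[
\sup_{\cD(\infty,\sigma-1)}\|u\|_{\rho/2}\leq\eta,\qquad\quad \|u(v)\|_{\rho/2}\leq\eta\,(1+v)^{-c\sigma}\quad\textrm{for } v>0.
\]
\end{Theorem}

We make three comments. Firstly, the hypothesis can be expressed through the data at $v=0$. It holds if the time derivatives computed from the equation obey $\sum_n(\sigma+1)^n\|\p_v^nu(0)\|_\rho/n!\leq\epsilon$. Secondly, there are many such solutions: every Gaussian wave packet of small amplitude emerging from the past horizon produces one (Corollary \ref{packets}). Finally, the result has limits. We do not treat the Einstein equations, we need $\sigma$ to be large, and we cannot decide whether a particular value of $\mu$, such as $\mu=0$, is admissible.

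Linear analytic waves decay polynomially, but this alone does not give the theorem. At time $T$ only frequencies $\gtrsim\log T$ survive. A resonant interaction among them can amplify its output by a factor $T$, which uses up a fixed amount of analyticity. If this happened at every scale, any initial $\sigma$ would be exhausted. Our main task is to cross each interval $[T,T^{3/2}]$ with a \emph{summable} loss.

\begin{Proposition}\label{prop}
Fix $M$ and a compact interval $I\subset(\frac12,\infty)$. Let $c_0>0$ be the constant in the resolvent bound \eqref{expbound} below, and set
\[
\Omega_k=(3/2)^k,\qquad \delta_k=k^{-2},\qquad T_k=e^{c_0\Omega_k},\qquad \sigma_*=18c_0 .
\]
For $\nu\in I$ outside a null set, which is independent of the $a_p$, the following holds for all large $k$. Let $\sigma\geq\sigma_*+1$, $\rho\geq10\delta_k$, $\gamma=1/T_{k+1}$, and
\[
F(v)=\int_\R e^{-i(\xi+i\gamma)v}\hat F(\xi)\,d\xi,\qquad \|\Pi_\ell\hat F(\xi)\|_Y\leq e^{-\rho\ell-\sigma\max(|\xi|,\Omega_k)},
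\]
with $Y$ the weighted $L^2$ space of \S\ref{spaces}. Then \eqref{eq} has a solution $\tilde u$ on $\{\Re v\leq4T_{k+1},\ |\Im v|\leq\sigma-10\delta_k\}$ such that
\[
\|\tilde u(v)\|_{\rho-10\delta_k}\leq\min(1,e^{\gamma\Re v})\exp\Big(-\big(\sigma-\max(|\Im v|,\sigma_*)-9\delta_k\big)\Omega_k\Big).
\]
\end{Proposition}

Near the top of a wide strip only positive frequencies matter, so the dangerous interactions are those in which a trapped frequency is a sum of others, $\xi_0=\xi_1+\dots+\xi_N$. We show that the right hand side moves faster than the left as $\nu$ increases. The reason is that the radial period of a trapped light ray increases with its energy at fixed angular momentum. Trapped frequencies are too dense for us to exclude such coincidences entirely, but for almost every $\nu$ they are sparse. We then expand the solution in trees and show that no tree can meet many of them.

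Several of our tools are standard. The treatment of the linear problem through a semigroup regular at the horizon follows Warnick \cite{W}, and we use it in the form for a null foliation given by Gajic--Warnick \cite{GW}. Lemma \ref{semigroup} uses the redshift multiplier of Dafermos--Rodnianski \cite{DR}. An exponential bound of the type \eqref{expbound} underlies \cite{HS1}, and the slope $\Upsilon$ in Theorem \ref{slope} can be read off formally from the WKB quantisation rule in \cite{DHMS}. Counting small divisors in trees goes back to Siegel \cite{Siegel} and Eliasson \cite{El}. The use of the mass as a parameter is familiar from normal form theory \cite{BDGS}.

\section{The function spaces}\label{spaces}

Throughout, $\nu$ lies in a fixed compact interval $I\subset(\frac12,\infty)$. Constants $c,C$, and those implied by $\lesssim$ and $\asymp$, may depend on $M$ and $I$, and in nonlinear estimates on the $a_p$. We write $\lambda=\ell(\ell+1)$ and $V_\ell=\lambda w+V_0$. With $\kappa$ the surface gravity,
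\begin{equation}\label{geom}
\begin{gathered}
f=x^{-2}+O(1),\quad w=1+x^2+O(x^3)\quad\textrm{as }x\to0,\\
f\asymp w\asymp e^{-2\kappa x}\quad\textrm{as }x\to\infty,\qquad \p_x\log w=2(r-3M)/r^2 .
\end{gathered}
\end{equation}
On $(0,\infty)\times S^2$ with the product measure we define
\[
\|u\|_X=\|e^{-\kappa x}u\|_{L^2},\qquad \|F\|_Y=\|e^{\kappa x}F\|_{L^2},
\]
\[
\|u\|_H^2=\int e^{2\kappa x}|\p_xu|^2+w|\nabla_{S^2}u|^2+V_0|u|^2 .
\]
The last is the non-degenerate energy flux through an ingoing cone. Elements of $H$ vanish at $x=0$, which encodes the Dirichlet condition, and satisfy $\sup_x\|u\|_{L^2(S^2)}\lesssim\|u\|_H$.

We need two facts about spherical harmonics. In degree $\ell$, the $L^\infty$ norm is at most $C(1+\ell)^{1/2}$ times the $L^2$ norm. Also, a product of harmonics of degrees $\ell_1,\dots,\ell_p$, listed in any order, contains only degrees $\ell$ with
\begin{equation}\label{select}
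|\ell-\ell_1|\leq\ell_2+\dots+\ell_p.
\end{equation}
Set $\cJ F=\frac12\int_0^xF\,dx'$.

\begin{Lemma}\label{product}
For $p\geq2$ the map $(u_1,\dots,u_p)\mapsto\cJ(wr^{3-p}u_1\cdots u_p)$ is bounded on $\cH_\rho$, uniformly in $\rho\geq0$.
\end{Lemma}
\begin{proof}
By Hardy's inequality, $\|\Pi_\ell\cJ F\|_H\lesssim\|F\|_Y+(1+\ell)\|F\|_{L^1_xL^2(S^2)}$. Let $u_i$ have degree $\ell_i$, with $\ell_1$ the largest, and let $F=wr^{3-p}u_1\cdots u_p$. Since $wr^{3-p}\lesssim w^{1/2}f^{1/2}$, for $\ell\leq p\ell_1$ we obtain
\[
\|\Pi_\ell\cJ F\|_H\lesssim\Big(\|u_1\|_{L^\infty_xL^2}+(1+\ell_1)\|w^{1/2}u_1\|_{L^2}\Big)\|f^{1/2}u_2\|_{L^2_xL^\infty}\prod_{i\geq3}\|u_i\|_{L^\infty}.
\]
This is at most $C\|u_1\|_H\prod_{i\geq2}(1+\ell_i)^{1/2}\|u_i\|_H$. By \eqref{select}, at most $C\prod_{i\geq2}(1+\ell_i)$ values of $\ell$ occur, all with $\ell\leq\sum\ell_i$. Summing over $\ell$ and the $\ell_i$ gives the result.
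\end{proof}

\section{The time dependent problem}

On $\Pi_\ell H$, define $\cA u=q$ whenever $q\in\Pi_\ell H$ and $2q'=u''-V_\ell u$, where primes denote $x$-derivatives. Then \eqref{eq} reads
\begin{equation}\label{evol}
\p_vu=\cA u+\cJ Q(u)+\cJ F .
\end{equation}
For a source $e^{-i\omega v}F(x)$ of degree $\ell$, the linear equation is solved by $e^{-i\omega v}U(x)$ if
\begin{equation}\label{ode}
-U''-2i\omega U'+V_\ell U=F.
\end{equation}

Let $\phi_0\sim x^{1/2+\nu}$ at zero and $\phi_\infty\sim e^{i\omega x}$ at infinity be the regular and Jost solutions of $-\phi''+V_\ell\phi=\omega^2\phi$. Their Wronskian is continuous in $(\omega,\nu)$ for $\Im\omega\geq0$, and it does not vanish there. For $\Im\omega>0$ this is because $V_\ell>0$. For real $\omega\neq0$, $\phi_0$ is real while $\phi_\infty$ carries flux. For $\omega=0$, $\phi_0$ is convex and unbounded while $\phi_\infty\to1$.

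The kernel $e^{-i\omega(x-x')}\phi_0(\min(x,x'))\phi_\infty(\max(x,x'))$, divided by the Wronskian, therefore defines a solution $U=R_\ell(\omega)F$ of \eqref{ode}. For fixed $\ell$ the kernel is $O(1+x')$, so $R_\ell(\omega):Y\to X$ is bounded locally uniformly on $\Im\omega\geq0$. For $\Im\omega>0$ we have
\begin{equation}\label{transport}
U'(x)=\int_x^\infty e^{2i\omega(x'-x)}(F-V_\ell U)\,dx' .
\end{equation}
It follows that $U\in H$ and $(-i\omega-\cA)U=\cJ F$.

\begin{Lemma}\label{semigroup}
$\cA$ generates a $C^0$-semigroup $\cS(v)$ on $\cH_\rho$, bounded uniformly in $v,\rho\geq0$.
\end{Lemma}
\begin{proof}
It is enough to work on $\Pi_\ell H$ with constants independent of $\ell$. Let $\chi$ be a smooth non-decreasing function, equal to $0$ for $x\leq1$ and to $1$ for $x\geq2$. Put $\beta=\chi/f$ and
\[
\cE_0(u)=\int|u'|^2+V_\ell|u|^2,\qquad\cE_1(u)=\int\beta|u'|^2 ,
\]
so that $\cE_0+\cE_1\asymp\|\cdot\|_H^2$. We have $\beta'\geq c\beta$. Since $V_\ell/f=\lambda r^{-2}+z+2Mr^{-3}$, we also have $|(\beta V_\ell)'|\lesssim V_\ell$. If $q=\cA u$, integration by parts in the associated sesquilinear forms gives
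\begin{align*}
\Re\cE_0(q,u)&=-2\Re\int q\bar q'\leq0,\\
2\Re\cE_1(q,u)&=\Re\int\beta(u''-V_\ell u)\bar u'\leq-c\,\cE_1(u)+C\cE_0(u).
\end{align*}
Here each boundary term either vanishes along a sequence or has a favourable sign. Thus $\cA-C$ is dissipative. Since $\cJ:\Pi_\ell Y\to\Pi_\ell H$ is onto, so is $-i\omega-\cA$ for $\Im\omega>0$, and the Lumer--Phillips theorem applies. The two inequalities show that $\cE_0$ does not increase and that $\cE_1$ stays bounded.
\end{proof}

By a \emph{solution} on a region of the $v$-plane we mean a continuous $\cH_\rho$-valued function which satisfies the Duhamel form of \eqref{evol} on each horizontal segment. By Lemmas \ref{product} and \ref{semigroup}, bounded data can be evolved uniquely for a uniform time. For $F=0$ the flow is a uniform limit of Picard iterates, so it is a holomorphic map. A holomorphic solution on a rectangle therefore continues holomorphically to the right for as long as it stays bounded.

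\section{The Laplace transformed operator}

In this section $\omega=\xi+iy$ with $y>0$, and $\|R_\ell(\omega)\|$ is the norm from $Y$ to $X$. The operator acts only in $x$, so we may take all functions to be scalar.

\begin{Lemma}\label{basic}
Let $U=R_\ell(\omega)F$. Uniformly in $\ell$,
\begin{align}
\|R_\ell(\omega)\|&\lesssim1+\frac1{y(1+|\xi|)},\label{trivial}\\
\|U\|_H+\sup_x|rU|&\lesssim(1+|\omega|+\ell)^3\big(\|U\|_X+\|F\|_Y\big).\label{elliptic}
\end{align}
\end{Lemma}
\begin{proof}
Multiply \eqref{ode} by $\bar\omega\bar U$, and separately by $e^{-2\kappa x}\bar U$. Integrating and taking imaginary parts gives
\[
y\,\cE_0(U)\leq|\omega|\,\|F\|_Y\|U\|_X,\qquad|\xi|\,\|U\|_X\lesssim(1+y)\|U'\|_{L^2}+\|F\|_Y .
\]
If $|\xi|\leq1+y$, then \eqref{trivial} follows from the first estimate and $\|U\|_X^2\lesssim\cE_0(U)$. Otherwise it follows on inserting the first estimate into the second.

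On $x\geq1$, \eqref{transport} bounds $e^{\kappa x}U'$ in $L^2$ by $C(1+\lambda)\|U\|_X+C\|F\|_Y$. On $x\leq1$, we multiply \eqref{ode} by $(1-\chi)^2\bar U$ and integrate. Together these bound $\|U\|_H$ as in \eqref{elliptic}, with exponent $2$ in place of $3$. Finally, $|U|''\geq-|F+2i\omega U'|$ as a distribution. Hence $|U(x)|\leq x(|U(1)|+\|F+2i\omega U'\|_{L^1(0,1)})$ for $x\leq1$, which bounds $rU$.
\end{proof}

\subsection{Trapped frequencies}
We next show that the resolvent can be large only because of waves confined to the well. Define $x_0>x_*$ by $w(x_0)=\frac14$.

\begin{Theorem}\label{trap}
There is $B_0$ with the following property. If $\|R_\ell(\omega)\|\geq B\geq B_0$, then $\ell\geq1$ and $E:=\xi^2/\lambda$ satisfies
\begin{equation}\label{depth}
\tfrac12\leq E\leq w_*-c\,\ell^{-1}\log B .
\end{equation}
Moreover there is a function $u$ on $(0,x_0)$ with $u',u/x\in L^2$ such that
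\begin{gather}
\|u\|_{L^2}=1,\qquad\|-u''+(V_\ell-\xi^2)u\|_{L^2}\lesssim B^{-1},\label{quasi}\\
|u'|^2+\max(\xi^2-\lambda w,|\xi|)\,|u|^2\lesssim|\xi|/B\quad\textrm{where } x\geq x_* \textrm{ and } \lambda w\leq\xi^2+|\xi|.\label{outer}
\end{gather}
\end{Theorem}
\begin{proof}
By \eqref{trivial} we may assume $y\leq\kappa/2$. Choose $U=R_\ell(\omega)F$ with $\|U\|_X=1$ and $\|F\|_Y\leq\varepsilon:=2/B$. Put $u=e^{i\omega x}U$, $G=e^{i\omega x}F$ and $\tilde G=G+(\omega^2-\xi^2)u$. Then $u,u'\to0$ at infinity, and
\[
-u''+(V_\ell-\omega^2)u=G,\qquad-u''+(V_\ell-\xi^2)u=\tilde G .
\]
We have $\|G\|_{L^1}\lesssim\varepsilon$, $\int|Gu|\leq\varepsilon$ and
\begin{equation}\label{normal}
\|e^{-\kappa x/2}u\|_{L^2}\geq1 .
\end{equation}
Multiplying the first equation by $\bar\omega\bar u$ gives $y(\|u'\|_{L^2}^2+|\omega|^2\|u\|_{L^2}^2)\leq|\omega|\varepsilon$. As $|\omega^2-\xi^2|\leq2y|\omega|$ and $\Re\omega^2\leq\xi^2$, we obtain
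\begin{equation}\label{tools}
\int|\tilde G-G|\,|u'|\leq|\omega|\varepsilon,\qquad\quad|u|''\geq-|G|\quad\textrm{wherever }V_\ell\geq\xi^2 .
\end{equation}
Let $\xi_*$ be a large constant.

\emph{Step 1: $|\xi|\leq\xi_*$ is impossible.} By local boundedness of $R_\ell$ we may take $\ell$ large. Then there is $x_1\leq\infty$ such that $V_\ell\geq\xi^2$ on $(0,x_1)$, while $V_\ell\leq\xi^2$ and $V_\ell'\leq0$ beyond $x_1$. There the quantity $\mathsf e=|u'|^2+(\xi^2-V_\ell)|u|^2$ obeys $\mathsf e'\geq-2|\tilde G||u'|$. Integrating from infinity gives $\sup\mathsf e\lesssim\varepsilon+\varepsilon\sup\mathsf e^{1/2}$, so $|u'|^2\lesssim\varepsilon$ for $x\geq x_1$. On $(0,x_1)$, \eqref{tools} gives $|u|'\leq|u'(x_1)|+\|G\|_{L^1}$. Thus $|u|\lesssim\varepsilon^{1/2}x$ everywhere, contradicting \eqref{normal}.

\emph{Step 2: an estimate for $|\xi|\geq\xi_*$.} Given $m_0$ with $|\xi|\leq m_0^2\leq\xi^2/2$, let $m^2=\max(\xi^2-\lambda w,m_0^2)$. Put $b=m(x_*)^2/m^2$ for $x\leq x_*$ and $b=1$ for $x\geq x_*$. Both $b$ and $bm^2$ are non-decreasing, and $b\leq1$. Hence $\mathsf e=b(|u'|^2+m^2|u|^2)$ obeys
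\[
\mathsf e'\geq-m^{-1}|V_\ell-\xi^2+m^2|\,\mathsf e-2b|\tilde G||u'| .
\]
Gr\"onwall's inequality from infinity, together with \eqref{tools}, gives for any $x_1>0$
\begin{equation}\label{gron}
\begin{gathered}
|\xi||u|^2\leq\mathsf e\lesssim e^{2\mathcal I}|\xi|\varepsilon\quad\textrm{on }[x_1,\infty),\\
\mathcal I=\int_{x_1}^\infty\frac{V_0+(\lambda w-\xi^2+m_0^2)_+}{m}\,dx .
\end{gathered}
\end{equation}

\emph{Step 3: the outer region.} Take $m_0^2=|\xi|$, and let $x_1$ be the least $x\geq x_*$ with $\lambda w\leq\xi^2+|\xi|$. By \eqref{geom}, $-(\log w)'\gtrsim\min(1,x-x_*)$ for $x\geq x_*$. The set $\{x\geq x_*:|\lambda w-\xi^2|\leq|\xi|\}$ therefore has length $O(|\xi|^{-1/2})$. So $\mathcal I\lesssim1$, which gives \eqref{outer}. If $E<\frac12$, then $V_\ell\geq\xi^2$ on $(0,x_1)$, and there $|u|\leq|u(x_1)|+x\|G\|_{L^1}$ by \eqref{tools}. This contradicts \eqref{normal}. Hence $E\geq\frac12$, where $E=\infty$ if $\ell=0$.

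\emph{Step 4: the barrier.} Let $D=|\xi|(w_*-E)_+$ and $m_0^2=|\xi|(1+D/4w_*)$. Take $x_1=c/|\xi|$, with $c$ so small that $zf\geq\xi^2$ on $(0,x_1)$.

The function $(\lambda w-\xi^2+m_0^2)_+$ is $O(m_0^2)$. It is supported where $w\geq\frac14$ and $w_*-w\lesssim(1+D)/|\xi|$, a set of length $O(((1+D)/|\xi|)^{1/2})$. Its contribution to $\mathcal I$ is thus $O(1+D)$. On $(0,x_*/2)$ we have $m\gtrsim|\xi|$, because either $w_*-E\gtrsim1$ and $m_0\gtrsim|\xi|$, or $\xi^2-\lambda w\gtrsim\xi^2$ there. So $V_0$ contributes $O(1)$.

Using \eqref{tools} on $(0,x_1)$, we conclude that $\sup|u|^2\lesssim e^{CD}\varepsilon$. By \eqref{normal}, $D\geq c\log B$, which proves \eqref{depth}.

Finally, \eqref{normal} and Step 3 give $\|u\|_{L^2(0,x_0)}\asymp1$, and \eqref{trivial} gives $|\omega^2-\xi^2|\lesssim1/B$. Normalising $u$ proves \eqref{quasi}.
\end{proof}

In particular \eqref{depth} gives $\log B\lesssim\ell\asymp|\xi|$. Combining this with \eqref{elliptic}, we can fix $c_0>0$ such that
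\begin{equation}\label{expbound}
\|(-i\omega-\cA)^{-1}\Pi_\ell\|_{H\to H}\lesssim(1+\ell)^3e^{c_0|\xi|/2},\qquad0<y\leq1 .
\end{equation}

\subsection{Dependence on the mass}
For $1<E<w_*$, let $x_-<x_*$ solve $w(x_-)=E$, and define
\[
\cT(E)=\int_0^{x_-}\frac{dx}{\sqrt{E-w}},\qquad\Upsilon(E)=\frac{\pi}{2\sqrt E\,\cT(E)} .
\]
The denominator of $\Upsilon$ is the radial period of a trapped light ray. Put $\Upsilon=1$ for $E\leq1$. We show in Lemma \ref{period} that
\begin{equation}\label{ups}
\Upsilon\textrm{ is non-increasing},\qquad\Upsilon(E)^{-1}\asymp\log\big(2+(w_*-E)^{-1}\big).
\end{equation}
The next result says that the resolvent is large only near curves of slope approximately $\Upsilon$ in the $(\nu,\xi)$-plane. The sharp width $1/(\ell B)$ will be essential.

\begin{Theorem}\label{slope}
There is $c_1>0$ such that the following holds for large $L$, $B\geq e^L$ and $\ell\leq e^{L^2}$. Let $\xi,\tilde\xi>0$ and $\nu,\tilde\nu\in I$, with $|\xi-\tilde\xi|\leq L^{-3}$ and $|\nu-\tilde\nu|\leq L^{-3}$. Suppose that for some $y,\tilde y>0$ we have $\|R_\ell(\xi+iy)\|\geq B$ at the parameter $\nu$, and $\|R_\ell(\tilde\xi+i\tilde y)\|\geq B$ at the parameter $\tilde\nu$. Then
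\[
\big|\xi-\tilde\xi-\Upsilon(\xi^2/\lambda)(\nu-\tilde\nu)\big|\lesssim L^{-c_1}|\nu-\tilde\nu|+\frac1{\ell B}.
\]
\end{Theorem}
\begin{proof}
Let $u,\tilde u$ be given by Theorem \ref{trap}, and apply Green's identity on $(0,x_0)$. There is no boundary term at $0$, and that at $x_0$ is $O(1/B)$ by \eqref{outer}. Thus
\[
(\xi^2-\tilde\xi^2)\langle u,\tilde u\rangle=(\nu^2-\tilde\nu^2)\langle fu,\tilde u\rangle+O(1/B).
\]
By Lemma \ref{wkb}, $|\langle u,\tilde u\rangle|\geq\frac12$ and $\langle fu,\tilde u\rangle=(\xi/\nu)(\Upsilon(\xi^2/\lambda)+O(L^{-c}))\langle u,\tilde u\rangle$. Divide by $(\xi+\tilde\xi)\langle u,\tilde u\rangle$.
\end{proof}

\section{Coincidences between trapped frequencies}

In this section and the next, $k$ is large. We write $\Omega=\Omega_k$, $\delta=\delta_k$ and
\[
\tau=\log T_{k+1}=\tfrac32c_0\Omega,\qquad\gamma=e^{-\tau},\qquad L=\delta\Omega,\qquad A=e^L,\qquad K=\tau/\delta .
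\]
Note that $L$, $\tau$ and $K$ grow exponentially in $k$, that $K/L\asymp k^4$, and that $A$ grows doubly exponentially. Define
\[
g_\ell(\xi)=\sup_{y\geq\gamma}\|R_\ell(\xi+iy)\| ,
\]
which is an even, lower semicontinuous function of $\xi$. By \eqref{trivial}, $g_\ell\lesssim e^\tau$. We call $(\ell,\xi)$ \emph{resonant} if $g_\ell(\xi)>A$. In that case \eqref{trivial} and \eqref{depth} give $|\xi|\asymp\ell$ and $L\lesssim\ell\lesssim e^\tau$. In particular $\ell\leq e^{L^2}$, so Theorem \ref{slope} is available.

\begin{Lemma}\label{mass}
For all $\ell\geq1$ and $\xi'\in\R$,
\[
\int_{\{g_\ell>A\}}g_\ell(\xi)\,e^{-\delta|\xi-\xi'|}\,d\xi\leq L^5/\ell .
\]
\end{Lemma}
\begin{proof}
Let $B\geq A$. By Theorem \ref{slope} with $\tilde\nu=\nu$, the set $\{g_\ell>B\}$ meets each unit interval in measure $O(L^3/(\ell B))$. Integrating over $A\leq B\lesssim e^\tau$ and summing over unit intervals bounds the integral by $CL^3\tau/(\delta\ell)$.
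\end{proof}

\begin{Definition}\label{coin}
A \emph{coincidence} is a list of resonant pairs $(\ell_0,\xi_0),\dots,(\ell_N,\xi_N)$, with $N\geq2$, such that
\begin{enumerate}[(i)]
\item all $\xi_i>0$, and $\xi_0=\xi_1+\dots+\xi_N$;
\item $|\ell_0-\ell_1|\leq\ell_2+\dots+\ell_N\leq K$;
\item $g_{\ell_i}(\xi_i)>A\ell_0/K$ for $i\geq2$.
\end{enumerate}
Let $\cZ(\nu)$ be the set of integers $\lfloor\xi_0\rfloor$ arising from coincidences. We say $\nu$ is \emph{good at level $k$} if $\sum_{n\in\cZ(\nu)}n^{-1}\leq A^{-1/2}$.
\end{Definition}

\begin{Lemma}\label{trans}
For a coincidence, let $\lambda_i=\ell_i(\ell_i+1)$, $E_i=\xi_i^2/\lambda_i$ and $\Upsilon_i=\Upsilon(E_i)$. Then
\[
\Upsilon_1+\dots+\Upsilon_N-\Upsilon_0\geq L^{-c_1/2}.
\]
\end{Lemma}
\begin{proof}
For $i\geq2$, \eqref{depth} gives $w_*-E_i\gtrsim1/K$, so $\Upsilon_i\gtrsim1/k$ by \eqref{ups}. The function $\sqrt{\ell(\ell+1)}$ is increasing and subadditive, so $\lambda_0^{1/2}\leq\sum_{i\geq1}\lambda_i^{1/2}$. With (i) this gives $E_0\geq\min_{i\geq1}E_i$, and hence $\Upsilon_0\leq\max_{i\geq1}\Upsilon_i$. The quantity to be estimated is thus at least $\min_{i\geq1}\Upsilon_i$, and we are done unless $\Upsilon_1<L^{-c_1/2}$.

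In that case $w_*-E_1\lesssim\varepsilon:=\exp(-cL^{c_1/2})$, and \eqref{depth} forces $\ell_1\gtrsim1/\varepsilon$. Since $\xi_0\geq\xi_1$ and $\ell_0\leq\ell_1+K$, we get $w_*-E_0\lesssim K\varepsilon$. Hence $\Upsilon_0\lesssim L^{-c_1/2}$, and $\Upsilon_2-\Upsilon_0\gtrsim1/k$.
\end{proof}

\begin{Theorem}\label{good}
Almost every $\nu\in I$ is good at all sufficiently large levels.
\end{Theorem}
\begin{proof}
Divide the real line into cells of length $L^{-3}$. The \emph{pattern} of a coincidence consists of $N$, the $\ell_i$, and the cells containing the $\xi_i$ and $\nu$.

Fix $\ell_0$. Since each $\ell_i\gtrsim L$, we have $N\lesssim k^4$. For each $i\geq2$ there are $O(K^2L^3)$ choices of $\ell_i$ and its cell. For $i=1$ there are $O(\ell_0K^2L^3)$ choices, by (ii). There are then $O(N)$ possible cells for $\xi_0$, and $O(L^3)$ for $\nu$. In all there are at most $\ell_0e^{Ck^5}$ patterns.

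Suppose that the same pattern occurs at $\nu$ and $\tilde\nu$. Apply Theorem \ref{slope} to each index, with $B=A$ for $i=0,1$ and $B=\max(A,A\ell_0/K)$ for $i\geq2$. As $\ell_1\geq\ell_0/(K+1)$, in every case $1/(\ell_iB)\lesssim K/(\ell_0A)$. Using (i) for both coincidences, and Lemma \ref{trans}, we find
\[
\big(L^{-c_1/2}-CNL^{-c_1}\big)|\nu-\tilde\nu|\lesssim\frac{NK}{\ell_0A}.
\]
So each pattern occurs only for $\nu$ in an interval of length at most $e^{Ck}/(\ell_0A)$. When it occurs, it contributes $O(1/\ell_0)$ to $\sum_{n\in\cZ(\nu)}n^{-1}$. This sum is therefore dominated by a step function of $\nu$ with integral at most
\[
\sum_{1\leq\ell_0\lesssim e^\tau}\frac{e^{Ck^5}}{\ell_0A}\leq A^{-3/4}.
\]
The $\nu$ which are not good at level $k$ lie in a set of measure at most $A^{-1/4}$. This is summable in $k$, and the Borel--Cantelli lemma applies.
\end{proof}

\section{The tree expansion}

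We now prove Proposition \ref{prop}. By Theorem \ref{good} we may assume that $\nu$ is good at level $k$.

\subsection{The series}
Consider ordered rooted trees in which each vertex is a leaf or has between $2$ and $p_0$ children. There are at most $C^n$ such trees with $n$ leaves, and each has fewer than $2n$ vertices. Give each leaf $i$ a frequency $\xi_i\in\R$. Give each vertex $\alpha$ a degree $\ell_\alpha$, subject to the rule \eqref{select} at internal vertices. Summing over the leaves at or below $\alpha$, put
\[
\xi_\alpha=\sum\xi_i,\qquad\omega_\alpha=\sum(\xi_i+\sqrt{-1}\,\gamma),\qquad S_\alpha=\sum(1+|\xi_i|+\ell_i).
\]
Then $\ell_\alpha,|\omega_\alpha|\leq S_\alpha$. Write $g_\alpha=g_{\ell_\alpha}(\xi_\alpha)$.

Define $U_\alpha=R_{\ell_\alpha}(\omega_\alpha)F_\alpha$, where $F_i=\Pi_{\ell_i}\hat F(\xi_i)$ at a leaf, and
\[
F_\alpha=-\Pi_{\ell_\alpha}\big(a_pwr^{3-p}U_{\beta_1}\cdots U_{\beta_p}\big)
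\]
at a vertex with children $\beta_1,\dots,\beta_p$. With $o$ denoting the root, set
\begin{equation}\label{series}
\tilde u(v)=\sum_{\textrm{trees}}\ \sum_{\textrm{degrees}}\ \int e^{-i\omega_ov}U_o\,d\xi_1\cdots d\xi_n .
\end{equation}
Each integrand solves the linear equation with source $e^{-i\omega_ov}F_o$. By Lemma \ref{product}, $\tilde u$ solves \eqref{eq} provided \eqref{series} converges absolutely and uniformly in $\cH_{\rho-10\delta}$.

By \eqref{elliptic},
\[
\|U_\alpha\|_X\leq g_\alpha\|F_\alpha\|_Y,\qquad\|U_\alpha\|_H+\|rU_\alpha\|_{L^\infty}\lesssim S_\alpha^4(1+g_\alpha)\|F_\alpha\|_Y .
\]
List the children of $\alpha$ so that $S_{\beta_1}$ is largest. Since $w\lesssim e^{-2\kappa x}$, we have $\|F_\alpha\|_Y\lesssim\|U_{\beta_1}\|_X\prod_{j\geq2}\|rU_{\beta_j}\|_{L^\infty}$. The polynomial factors telescope, because
\[
\prod_{j\geq2}S_{\beta_j}\leq p_0\,S_\alpha^{-1}\prod_{j\geq1}S_{\beta_j}.
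\]
Their product over the tree is thus at most $C^n\prod_iS_i^C$. The same telescoping, with the $|\xi_i|$ omitted from $S_\alpha$, applies to the number of degrees permitted by \eqref{select}. Once the degrees of the leaves are fixed, there are at most $C^n\prod_i(1+\ell_i)$ choices for the others.

Put $m_i=\max(|\xi_i|,\Omega)$. Recall that $\ell_o\leq\sum\ell_i$ and $\gamma\Re v\leq4$. The terms of \eqref{series} with $n$ leaves therefore have total norm at most
\begin{equation}\label{majorant}
C^n\min(1,e^{\gamma\Re v})\sum_{\ell_1,\dots,\ell_n}\max\int\prod_\alpha(1+g_\alpha)\prod_iS_i^Ce^{-10\delta\ell_i-\sigma m_i+\xi_i\Im v}\,d\xi ,
\end{equation}
where the maximum is over trees and internal degrees. As $g_\ell$ is even, we may assume $\Im v\geq0$.

\subsection{Counting resonant vertices}
Fix a tree, its degrees and its frequencies. Call $\alpha$ resonant if $g_\alpha>A$. Form a forest from the leaves and the resonant vertices, by joining each to the nearest resonant vertex above it, if there is one. From now on `child' refers to this forest. A vertex which is not a leaf has at least two children. The quantities $\xi_\alpha$ and $S_\alpha$ are the sums of those of the children, and \eqref{select} still holds, by iteration.

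A resonant vertex is \emph{free} if it is a leaf, or has a non-resonant leaf as a child. Otherwise it is \emph{bound}, and all its children are resonant. At each bound vertex choose a child with largest $S_\beta$, and call the other children \emph{minor}. We assign each bound vertex $\alpha$ to the first of the following types which applies.
\begin{enumerate}[(1)]
\item The $S_\beta$ of its minor children sum to at least $K$.
\item Some child has $\xi_\beta\leq0$, or $\xi_\alpha-\max_\beta\xi_\beta<\Omega/2$.
\item It forms a coincidence with its children, the minor ones taking the indices $i\geq2$.
\item Some minor child is bound.
\item None of the above.
\end{enumerate}
If $\alpha$ is not of type (1) or (2), then conditions (i) and (ii) of Definition \ref{coin} hold. A vertex of type (5) must therefore violate (iii). It has a free minor child $\beta$ with
\begin{equation}\label{donor}
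g_\beta\leq A\ell_\alpha .
\end{equation}
We choose one such child and call it the \emph{donor} of $\alpha$.

\begin{Lemma}\label{count}
Let $S=\sum_iS_i$ and $D=\sum_i(\Omega-\xi_i)_+$, summed over the leaves. The number of vertices of types (1)--(4) is at most $(3\delta S+9c_0D)/\tau$.
\end{Lemma}
\begin{proof}
\emph{Type (1).} We claim that there are at most $(2S_\alpha/K-1)_+$ such vertices at or below $\alpha$, and argue by induction. If two or more children have such vertices at or below them, add their bounds. If exactly one does, use that $S_\alpha$ exceeds its $S_\beta$ by at least $K$ when $\alpha$ has type (1). If none does, use that $S_\alpha\geq K$ when $\alpha$ has type (1). The total is at most $2S/K$.

\emph{Type (2).} For a vertex which is not a leaf, let
\[
d_\alpha=\sum_\beta(\Omega-\xi_\beta)_+-(\Omega-\xi_\alpha)_+ .
\]
If $\xi_\alpha<\Omega$ then $d_\alpha\geq\Omega$, since there are at least two children. If $\xi_\alpha\geq\Omega$ then $d_\alpha\geq0$, and either condition in (2) gives $d_\alpha\geq\Omega/2$. The sum of the $d_\alpha$ telescopes and is at most $D$. So there are at most $2D/\Omega$ vertices of type (2).

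\emph{Type (3).} For $s>0$, say that a vertex which is not a leaf \emph{rises} through $s$ if $\max_\beta\xi_\beta<s\leq\xi_\alpha$, and \emph{falls} through $s$ if $\xi_\alpha<s\leq\max_\beta\xi_\beta$. Let $N_\uparrow(s)$ and $N_\downarrow(s)$ count such vertices.

Rising vertices with no rising vertex below them have disjoint sets of leaves and $S_\alpha\geq s$. For any other rising vertex $\alpha$, take a path down to a rising vertex with none in between. It contains a falling vertex, whose nearest rising ancestor is $\alpha$. Hence $N_\uparrow(s)\leq S/s+N_\downarrow(s)$. Telescoping again,
\[
\int_0^\infty N_\downarrow(s)\,ds\leq\sum_\alpha\Big(\sum_\beta(\xi_\beta)_+-(\xi_\alpha)_+\Big)\leq\sum_i(-\xi_i)_+\leq D .
\]
A vertex of type (3) rises through every $s\in(\xi_\alpha-\Omega/2,\xi_\alpha)$. This interval lies in $Z=\bigcup_{j\in\cZ(\nu)}(j-\Omega/2,j+1)$. Since $\nu$ is good, $\cZ(\nu)\subset[A^{1/2},\infty)$ and $\int_Zds/s\lesssim\Omega A^{-1/2}$. Integrating $N_\uparrow$ over $Z$ shows that there are at most $CA^{-1/2}S+2D/\Omega$ vertices of type (3).

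\emph{Type (4).} Let $\beta$ be a bound minor child. Then $S_\beta<K$, so $\beta$ is not of type (1). Suppose it is not of type (2). Since $\ell_\beta\leq K$, condition (iii) is automatic, so $\beta$ is of type (3). This is impossible, as $\xi_\beta<K<A^{1/2}$. Thus each vertex of type (4) has a child of type (2), and there are at most $2D/\Omega$ of them.

The four bounds sum to $2S/K+CA^{-1/2}S+6D/\Omega$. Now use $K=\tau/\delta$ and $\tau=\frac32c_0\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Split the integral in \eqref{majorant} into at most $C^n$ pieces, on each of which the resonant vertices, those of type (5), and the donors are fixed. On each piece we bound $1+g_\alpha$ pointwise as follows. For a non-resonant vertex we use $2A$, and for a donor we use \eqref{donor}. For types (1)--(4) we use $Ce^\tau$, and by Lemma \ref{count} these factors have product at most $C^ne^{3\delta S+9c_0D}$. This last expression is a product over the leaves.

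Considering separately $\xi_i\geq\Omega$, $0\leq\xi_i\leq\Omega$ and $\xi_i\leq0$, we find
\[
\xi_i\Im v+9c_0(\Omega-\xi_i)_+\leq\max(\Im v,\sigma_*)\,m_i .
\]
Let $\varsigma=\sigma-\max(\Im v,\sigma_*)$, which is at least $10\delta$. Since $S_i^C\lesssim\delta^{-C}e^{\delta S_i}$ and $m_i\geq\Omega$, the total weight now attached to the leaf $i$ is at most
\[
Ck^Ce^{-(\varsigma-5\delta)\Omega}\,e^{-\delta(|\xi_i|+\ell_i)} .
\]

It remains to deal with the vertices of type (5), and the free vertices which are not donors. Call these \emph{active}. Assign to each free vertex $\alpha$ a leaf $i(\alpha)$, either $\alpha$ itself or a non-resonant child. If $\alpha$ has type (5), let $i(\alpha)$ be the leaf of its donor. For active $\alpha$ these leaves are distinct. Moreover, the only active vertices whose frequency involves $\xi_{i(\alpha)}$ are $\alpha$ and its ancestors.

Drop all restrictions on the domain of integration, except that $g_\alpha>A$ for active $\alpha$. We integrate in the variables $\xi_{i(\alpha)}$ one at a time, treating ancestors first. By Lemma \ref{mass}, each integration gives at most $2L^5/\ell_\alpha$. For type (5), the factor $1/\ell_\alpha$ cancels the factor $\ell_\alpha$ in \eqref{donor}. Each remaining integral, and each sum over an $\ell_i$, gives $O(1/\delta)$.

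There are fewer than $2n$ vertices, so for large $k$ the expression \eqref{majorant} is at most
\[
\min(1,e^{\gamma\Re v})\big(Ck^CL^{10}A^7e^{-\varsigma\Omega}\big)^n\leq\min(1,e^{\gamma\Re v})\big(A^8e^{-\varsigma\Omega}\big)^n .
\]
As $A^8e^{-\varsigma\Omega}\leq A^{-2}$, the sum over $n\geq1$ converges and obeys the stated bound.
\end{proof}

\section{The late time behaviour}

\subsection{Global existence and decay}
Constants may now depend also on $\sigma$ and $\rho$, but not on $k$.

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to treat $\nu\in I$ outside the null set of Proposition \ref{prop}, and $\eta\leq\frac12$. Set $\sigma_0=10(\sigma_*+2)$. Let $k_0$ be large, so that in particular $12\sum_{k\geq k_0}\delta_k<\min(1,\rho/2)$. Starting from $\sigma_{k_0}=\sigma$ and $\rho_{k_0}=\rho$, put $\sigma_{k+1}=\sigma_k-12\delta_k$ and $\rho_{k+1}=\rho_k-12\delta_k$. We prove by induction that $u$ extends to $\cD(4T_k,\sigma_k)$, with
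\begin{equation}\label{ind}
\sup_{\cD(4T_k,\sigma_k)}\|u\|_{\rho_k}\leq\eta,\qquad\quad\|u(v)\|_{\rho_k}\leq e^{-3\sigma\Omega_k/5}\quad\textrm{for }T_k\leq v<4T_k .
\end{equation}
For $k=k_0$ this follows from the local theory if $\epsilon$ is small. Assume it for $k$, and write $T=T_k$, $\Omega=\Omega_k$ and $\delta=\delta_k$.

\emph{Step 1: decay of the low frequencies.} We claim that
\begin{equation}\label{low}
\|u(v_0)\|_{\rho_k-\delta}\lesssim e^{-(\sigma_k-\delta)\Omega},\qquad2T\leq v_0\leq3T .
\end{equation}
Take $\zeta\in C_c^\infty((1,4))$ equal to $1$ on $[\frac32,\frac72]$. With $\omega=\xi+i/T$, let $W_j(\xi)=\int_\R e^{i\omega v}\zeta^{(j)}(v/T)u\,dv$. Then
\[
(-i\omega-\cA)W_j=T^{-1}W_{j+1}+\int_\R e^{i\omega v}\zeta^{(j)}(v/T)\cJ Q(u)\,dv .
\]
The last term is $O(Te^{-6\sigma\Omega/5})$ in $\cH_{\rho_k}$. Fix an integer $m\geq2+2\sigma/c_0$ and iterate $m$ times, using \eqref{expbound}. Since $e^{c_0\Omega/2}=T^{1/2}$, we get
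\[
\|W_0(\xi)\|_{\rho_k-\delta}\lesssim\delta^{-3m}e^{C(|\xi|-\Omega)_+}\big(T^{3/2}e^{-6\sigma\Omega/5}+T^{1-m/2}\big)\lesssim k^Ce^{C(|\xi|-\Omega)_+}e^{-\sigma\Omega}.
\]
The Fourier transform of $\varphi(s)=e^{-s^2}\sin(\Omega s)/(\pi s)$ is $O(\exp(-\frac14(|\xi|-\Omega)_+^2))$. By Parseval's identity,
\[
\Big\|\int_\R\varphi(v-v_0)e^{-v/T}\zeta(v/T)u(v)\,dv\Big\|_{\rho_k-\delta}\lesssim\Omega k^Ce^{-\sigma\Omega}.
\]
Now split the sine into exponentials, and move the part of the contour over $[\frac32T,\frac72T]$ to $\Im v=\pm(\sigma_k-\delta)$. By the residue theorem the same integral equals $e^{-v_0/T}u(v_0)+O(e^{-(\sigma_k-\delta)\Omega}+e^{-T^2/4})$. This proves \eqref{low}.

\emph{Step 2: restarting the evolution.} Let $v_c=\frac52T$ and $\theta(v)=\pi^{-1/2}\int_{-\infty}^{v-v_c}e^{-s^2}ds$. Then $\theta u$ solves \eqref{eq} with source
\[
F_1=2\theta'\p_xu+\theta Q(u)-Q(\theta u).
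\]
In each of our norms, $\|\cJ F_1\|\lesssim e^{-(\Re v-v_c)^2}\|u\|$ as long as $\|u\|\leq1$. Let $\Gamma_\pm$ be the segment from $2T\pm i(\sigma_k-\delta)$ to $3T\pm i(\sigma_k-\delta)$. With $\gamma=1/T_{k+1}$, define
\[
\hat F(\xi)=\frac1{2\pi}\int_{\Gamma_\pm}e^{i(\xi+i\gamma)s}F_1(s)\,ds,\qquad\pm\xi>0 .
\]
For $|\xi|\geq\Omega$ we estimate this directly. For $|\xi|\leq\Omega$ we move the contour to the real axis and use \eqref{low}. For large $k$ this gives
\[
\|\Pi_\ell\hat F(\xi)\|_Y\leq e^{-(\rho_k-2\delta)\ell-(\sigma_k-2\delta)\max(|\xi|,\Omega)} .
\]
Proposition \ref{prop} provides a solution $\tilde u$ on $\{\Re v\leq4T_{k+1},\ |\Im v|\leq\sigma_{k+1}\}$, with source
\[
F(v)=\frac1{2\pi i}\Big(\int_{\Gamma_-}-\int_{\Gamma_+}\Big)\frac{e^{\gamma(v-s)}F_1(s)}{s-v}\,ds .
\]
Given $v$, choose $a\in\{T/5,T/4\}$ which differs from $|\Re v-v_c|$ by at least $1$. Discard the parts of $\Gamma_\pm$ with $|\Re s-v_c|>a$, and close the contour with vertical segments. By the Gaussian bound on $F_1$ and Cauchy's formula,
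\begin{equation}\label{error}
\big\|\cJ F(v)-1_{\{2T\leq\Re v\leq3T\}}\cJ F_1(v)\big\|_{\rho_k}\lesssim e^{-T^2/30}e^{\gamma\Re v}.
\end{equation}

\emph{Step 3: comparison.} We work in $\cH_{\rho_{k+1}}$, on a horizontal line with $|\Im v|<\sigma_{k+1}$. There $\|\tilde u\|\leq e^{-\delta\Omega}\min(1,e^{\gamma\Re v})$, whose integral along the line is $O(T^{3/2})$. Since $\cS$ is bounded, we may apply Duhamel's formula from $-\infty$. By \eqref{error} and Gr\"onwall's inequality, $\|\tilde u\|\leq e^{-T^2/40}$ at $\Re v=2T$. The same is true of $\theta u$.

From there onwards, for as long as $\|u\|\leq1$, the sources of $\theta u$ and $\tilde u$ differ by $O(e^{-T^2/30})$. The interval has length $O(T^{3/2})$, so Gr\"onwall's inequality gives $\|\theta u-\tilde u\|\leq e^{-T^2/50}$. For $\Re v\geq3T$ we have $|\theta|\geq\frac12$, and hence
\[
\|u\|\leq2\|\tilde u\|+2e^{-T^2/50}\leq\eta .
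\]
By continuity, $u$ extends to $\cD(4T_{k+1},\sigma_{k+1})$ with this bound. On the real axis, Proposition \ref{prop} and the choice of $\sigma_0$ give
\[
\|u(v)\|_{\rho_{k+1}}\leq e^{-(\sigma-\sigma_*-2)\Omega}\leq e^{-3\sigma\Omega_{k+1}/5},\qquad3T_k\leq v<4T_{k+1}.
\]
This closes the induction. The right hand side equals $T_{k+1}^{-3\sigma/(5c_0)}$, which is at most $\eta(1+v)^{-\sigma/(2c_0)}$. These intervals cover $v\geq3T_{k_0}$, and for smaller $v$ we decrease $\epsilon$. The theorem follows with $c=1/(2c_0)$.
\end{proof}

\subsection{Waves emerging from the past horizon}
The function $v+2x$ is the retarded time. Let $h(s,\cdot)$ be a finite sum of Gaussians in $s$ multiplied by spherical harmonics, and put $u_h=\chi(x)h(v+2x,\cdot)$, with $\chi$ as in Lemma \ref{semigroup}.

\begin{Corollary}\label{packets}
Let $\mu$ be as in Theorem \ref{main}, and let $N>0$. For all sufficiently small $\epsilon$, equation \eqref{kg} has a solution defined for all $v\in\R$, such that $r\psi-\epsilon u_h\to0$ in $H$ as $v\to-\infty$ and $\sup|\psi(v,\cdot)|=O(v^{-N})$ as $v\to\infty$.
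\end{Corollary}
\begin{proof}
Take $\rho=1$ and $\sigma\geq\max(\sigma_0,N/c)$, and work on $\{\Re v<1,\ |\Im v|<\sigma\}$. Let $F_h$ be the left hand side of \eqref{eq} evaluated at $u_h$. The operator $2\p_v\p_x-\p_x^2$ annihilates $h(v+2x)$. Hence $\|F_h\|_Y$, like $\|f^{1/2}u_h\|_{L^2}$, is $O(e^{\kappa\Re v/2})$, while $u_h$ is bounded. The product estimate in the proof of Lemma \ref{product} uses only these norms of $u_h$, and always places one factor in $L^2_x$. For small $\epsilon$ the map
\[
u_1\mapsto\int_0^\infty\cS(s)\,\cJ\big(Q(\epsilon u_h+u_1)-\epsilon F_h\big)(v-s)\,ds
\]
is therefore a contraction on the holomorphic functions with $\|u_1(v)\|_\rho\leq C\epsilon e^{\kappa\Re v/2}$. At its fixed point, $u=\epsilon u_h+u_1$ solves \eqref{eq} with $F=0$. On $\cD(1,\sigma)$ the function $u_h$ is bounded in $\cH_\rho$, so Theorem \ref{main} applies.
\end{proof}

\appendix
\section{WKB estimates in the well}

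For $1<E<w_*$ and $0<x<x_-$, put $d=x_--x$ and $b=((E-1)(w_*-E))^{1/2}$. By \eqref{geom}, $w'\asymp x(x_*-x)$ on $(0,x_*)$. Therefore
\begin{equation}\label{shape}
x_-\asymp(E-1)^{1/2},\qquad E-w\asymp d(b+d),\qquad|w'|\lesssim b+d .
\end{equation}

\begin{Lemma}\label{period}
The properties \eqref{ups} hold, and $\Upsilon(E)=1+O((E-1)^{1/2})$ as $E\downarrow1$.
\end{Lemma}
\begin{proof}
By \eqref{shape}, $\cT\asymp\log(2+x_-/b)$, which gives the size of $\Upsilon$. Let $h=1/r$. Then $dx=dh/w$ and $(w-1)^{1/2}=h(1-2Mh)^{1/2}$. The substitution $1-w^{-1}=(1-E^{-1})\sin^2\vartheta$ gives
\[
\sqrt E\,\cT(E)=\int_0^{\pi/2}\frac{\sqrt{1-2Mh}}{1-3Mh}\,d\vartheta .
\]
The integrand is $1+O(h)$ and increases with $h$ for $h<1/(3M)$. At fixed $\vartheta$, $h$ increases with $E$. The remaining claims follow.
\end{proof}

\begin{Lemma}\label{wkb}
Under the hypotheses of Theorem \ref{slope}, let $u,\tilde u$ be given by Theorem \ref{trap}, and let $E=\xi^2/\lambda$. Then $|\langle u,\tilde u\rangle|\geq\frac12$, and
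\[
\langle fu,\tilde u\rangle=\frac\xi\nu\big(\Upsilon(E)+O(L^{-c})\big)\langle u,\tilde u\rangle .
\]
\end{Lemma}
\begin{proof}
Let $\Lambda=\lambda^{1/2}\gtrsim L$. We use the variable $s=\Lambda^{1/2}x$, rescale $u$ and $\tilde u$ to have norm one in $L^2(ds)$, and let primes denote $s$-derivatives. Put $P^2=\Lambda(E-w)$. By \eqref{geom} and \eqref{quasi},
\[
u''+(P^2-zs^{-2})u=G,\qquad\|G\|_{L^2}\lesssim L^{-3}+\Lambda^{-1}.
\]
The same holds for $\tilde u$, with the \emph{same} $P$ and with $\tilde z=\tilde\nu^2-\frac14$ in place of $z$. All estimates for $u$ below apply also to $\tilde u$. Since $f=\Lambda s^{-2}+O(1)$, it suffices to show that $E>1$ and
\begin{equation}\label{goal}
|\langle u,\tilde u\rangle|=1+O(L^{-c}),\qquad\langle s^{-2}u,\tilde u\rangle=\frac{\pi}{2\nu\cT}\langle u,\tilde u\rangle+O(L^{-c}).
\end{equation}

Let $s_*=\Lambda^{1/2}x_*$, and let $s_+>s_*$ be the outer zero of $P^2$. By \eqref{outer}, $\int_{s>s_+}|u|^2\lesssim1/B$ and $|uu'|(s_+)\lesssim1$. Multiplying the equation by $\bar u$ gives, for $0\leq s_1<s_+$,
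\begin{equation}\label{energy}
\int_{s_1}^{s_+}|u'|^2-P^2|u|^2\,ds\leq C+|uu'|(s_1),
\end{equation}
where the last term is absent if $s_1=0$.

\emph{Case 1: $e_0:=\Lambda(E-1)\leq L^{1/16}$.} Here $-P^2\geq cs^2-L^{1/16}$ on $(0,s_*)$, and $-P^2\gtrsim\Lambda^{1/2}(s_+-s)$ on $(s_*,s_+)$. Use \eqref{energy} with $s_1=0$, and Poincar\'e's inequality on an interval of length $\asymp\Lambda^{-1/6}$ ending at $s_+$. We find
\[
\int_0^{s_+}|u'|^2\lesssim L^{1/16},\qquad\int_{s>L^{1/8}}|u|^2\lesssim L^{-3/16}.
\]
Let $u_1=(1-\chi(L^{-1/8}s))u$. Since $P^2=e_0-s^2+O(\Lambda^{-1/2}s^3)$,
\[
\|(-\p_s^2+s^2+zs^{-2}-e_0)u_1\|_{L^2}\lesssim L^{-3/32}.
\]
The Friedrichs realisation of $-\p_s^2+s^2+zs^{-2}$ has an orthonormal basis of eigenfunctions $\phi_j$, with eigenvalues $4j+2\nu+2$ and $\|\phi_j/s\|_{L^2}^2=1/\nu$. Thus $e_0=4j+2\nu+2+O(L^{-3/32})$ for some $j$. In particular $E>1$, and the same $j$ serves for $\tilde u$. Moreover, $u_1$ differs from a multiple of $\phi_j$ by $O(e_0^{1/2}L^{-3/32})=O(L^{-1/16})$ in the form norm, which controls both $\|\cdot\|_{L^2}$ and $\|s^{-1}\cdot\|_{L^2}$.

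Let $\tilde\phi_i$ be the eigenfunctions for $\tilde\nu$. By Green's identity,
\[
\big(4(j-i)+2(\nu-\tilde\nu)\big)\langle\phi_j,\tilde\phi_i\rangle=(\nu^2-\tilde\nu^2)\langle s^{-2}\phi_j,\tilde\phi_i\rangle .
\]
For $i\neq j$ this gives $|\langle\phi_j,\tilde\phi_i\rangle|\lesssim L^{-3}/|i-j|$, so $|\langle\phi_j,\tilde\phi_j\rangle|=1+O(L^{-3})$. For $i=j$ it gives $\langle s^{-2}\phi_j,\tilde\phi_j\rangle=2(\nu+\tilde\nu)^{-1}\langle\phi_j,\tilde\phi_j\rangle$, which is also true when $\nu=\tilde\nu$. By Lemma \ref{period}, $\cT=\frac\pi2+O(L^{-c})$, and \eqref{goal} follows.

\emph{Case 2: $\Lambda(E-1)>L^{1/16}$.} By \eqref{depth}, $n:=\Lambda b^2\gtrsim L^{1/16}$. Let $s_-=\Lambda^{1/2}x_-$, $t=s_--s$ and $q=P(0)$. On $(0,s_-)$, \eqref{shape} gives
\[
P^2\asymp t(n^{1/2}+t),\qquad|P'|\lesssim P/t,\qquad|P''|\lesssim P/t^2,\qquad q\asymp s_-\gtrsim n^{1/2}.
\]
Also $\cT=\int_0^{s_-}P^{-1}ds$ satisfies $1\lesssim\cT\lesssim\log q\lesssim\log\Lambda\lesssim L^2$. In particular $\cT\|G\|_{L^2}\lesssim L^{-1/2}$.

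On $(0,1)$ we have $P^2=q^2+O(1)$, so $u''+(q^2-zs^{-2})u$ is $O(1)$ in $L^1$. The homogeneous solutions $\phi=(\pi s/2)^{1/2}J_\nu(qs)$ and $\phi^\sharp=(\pi s/2)^{1/2}Y_\nu(qs)$ have Wronskian $1$. They satisfy $|\phi(s)\phi^\sharp(s')|\lesssim\min(s,1/q)$ for $s\leq s'$. Since $u/s\in L^2$, variation of constants gives a number $a$ such that
\begin{equation}\label{bessel}
u=a\phi+O(\min(s,1/q))\quad\textrm{on }(0,1],\qquad u'(1)=a\phi'(1)+O(1).
\end{equation}

For $s\geq1$ we vary constants with respect to $P^{-1/2}e^{\pm i\Phi}$, where $\Phi=\int_0^sP$, as in the Liouville--Green method \cite[Chapter 6]{Olver}. The error is governed by
\[
\int_1^{s_--t}\Big(\big|P^{-1/2}(P^{-1/2})''\big|+\frac z{s^2P}\Big)ds\lesssim n^{-1/4}t^{-3/2}+n^{-1/2},
\]
and the source contributes $\int P^{-1/2}|G|\leq\cT^{1/2}\|G\|_{L^2}$. We match at $s=1$ using \eqref{bessel} and the large argument asymptotics of $J_\nu$. For $1\leq s\leq s_--1$ this gives
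\begin{equation}\label{lg}
\begin{gathered}
u=P^{-1/2}\Big(a\cos\big(\Phi-\tfrac{\pi\nu}2-\tfrac\pi4\big)+O(\varrho)\Big),\\
\varrho=n^{-1/4}|a|+q^{-1/2}+\cT^{1/2}\|G\|_{L^2}\lesssim L^{-c}\big(|a|+\cT^{-1/2}\big).
\end{gathered}
\end{equation}
Since $P$ is monotone, integration by parts shows that $P^{-1}$ times the square of the cosine has integral $\frac12\cT+O(n^{-1/4})$ over this interval. As $\|u\|_{L^2}=1$, we deduce that $|a|\lesssim\cT^{-1/2}$.

There is little mass elsewhere. By \eqref{bessel}, the interval $(0,1)$ contributes $O(1/q)$. For $n^{-1/6}\leq t\leq1$ the error integral is still bounded, so $|u|\lesssim P^{-1/2}$ and $|u'|\lesssim P^{1/2}$. For $0\leq t\leq n^{-1/6}$ we have $P^2\lesssim n^{1/3}$, so the bounds $|u|\lesssim n^{-1/12}$ and $|u'|\lesssim n^{1/12}$ persist up to $s_-$. These two regions contribute $O(n^{-1/4})$. Now \eqref{energy} with $s_1=s_-$ gives $\int_{s_-}^{s_+}|u'|^2+|P^2||u|^2\lesssim1$. Here $|P^2|\gtrsim n^{1/3}$ outside two end intervals of length $n^{-1/6}$, so by Poincar\'e's inequality the barrier contributes $O(n^{-1/3})$.

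If $\tilde a$ is the corresponding number for $\tilde u$, then \eqref{lg} yields
\[
\tfrac12\cT|a|^2,\ \tfrac12\cT|\tilde a|^2=1+O(L^{-c}),\qquad\langle u,\tilde u\rangle=\tfrac12\cT a\bar{\tilde a}+O(L^{-c}).
\]
The region $s\geq1$ contributes $O(1/q)$ to $\langle s^{-2}u,\tilde u\rangle$, since $|u|^2\lesssim1/q$ on $(1,s_-/2)$ and $s^{-2}\lesssim q^{-2}$ beyond. By \eqref{bessel},
\[
\langle s^{-2}u,\tilde u\rangle=a\bar{\tilde a}\,\frac\pi2\int_0^\infty J_\nu(s)J_{\tilde\nu}(s)\frac{ds}s+O(q^{-1/2}).
\]
The coefficient of $a\bar{\tilde a}$ is a Weber--Schafheitlin integral \cite[\S13.41]{Watson}. It equals
\[
\frac{\sin\frac\pi2(\nu-\tilde\nu)}{\nu^2-\tilde\nu^2}=\frac\pi{4\nu}+O(L^{-3}),
\]
which proves \eqref{goal}.
\end{proof}

\end{document}
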